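\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=0pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\DD}{\mathbb D}
\newcommand{\K}{\mathbb K}\newcommand{\D}{\mathrm D}\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ddiv}{div}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\cof}{cof}

\title{\textbf{Optimal regularity for weak extremals\\ of conformally invariant energies}}
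\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study conformally invariant elliptic integrands for maps from the plane to $\R^m$, where either $m=2$ or the integrand is frame indifferent. We prove that every $W^{1,2}$ solution of the Euler--Lagrange system is $C^{2,1}$, and is smooth outside the discrete set where its gradient vanishes. Neither stationarity nor polyconvexity is assumed, and $C^3$ regularity is false. As an application, the Dirichlet problem for the $L^p$ mean distortion in the disc has a diffeomorphic minimizer for every $1<p<\infty$, as conjectured by Iwaniec, Martin and Onninen.
\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^2\cong\C$ be a domain, let $m\ge2$, and consider the energy $\int_\Omega F(\D u)$ of maps $u\colon\Omega\to\R^m$. A \emph{weak extremal} is a $W^{1,2}_\loc$ solution of
\begin{equation}\label{EL}\ddiv F'(\D u)=0.\end{equation}
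It is \emph{stationary} if it also satisfies
\begin{equation}\label{inner}\ddiv T(\D u)=0,\qquad T(A)\equiv F(A)\,\mathrm{Id}-A^TF'(A).\end{equation}
Our integrands are smooth on $\R^{m\times2}\setminus\{0\}$, conformally invariant and elliptic: for some $\nu>0$,
\begin{align}
F(tAR)&=t^2F(A)&&\text{for } t\ge0,\ R\in\mathrm{SO}(2),\tag{C}\label{C}\\
F''(A)[X,X]&\ge\nu|X|^2&&\text{for } A\ne0,\ \operatorname{rank}X=1.\tag{E}\label{E}
\end{align}
We call $F$ \emph{frame indifferent} if $F(QA)=F(A)$ for all $Q\in\mathrm O(m)$.

\subsection{Brief overview of earlier results}
Without symmetries, ellipticity does not give regularity. Smooth, strongly polyconvex integrands can have Lipschitz weak extremals which are nowhere $C^1$ \cite{MS,Sz}, and even minimizers which are not $C^1$ \cite{GT2}. One exception is the area integrand, whose Lipschitz weak extremals in two variables are smooth \cite{HMT}.

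The closest work is that of Guerra and Tione \cite{GT}. They take $m=2$ and
\begin{equation}\label{GTclass}F(A)=f(|A|^2,\det A),\end{equation}
where $f$ is convex, $1$-homogeneous, smooth away from $0$, even in the second variable, and has $f_1$ bounded below by a positive constant. Such integrands are frame indifferent and satisfy \eqref{C} and \eqref{E} \cite[Lemma 2.7]{GT}. They prove that \emph{stationary} points are smooth outside a discrete set and lie in $W^{s,2}_\loc$ for some $s>\frac32$, with uniform estimates for $s<\frac32$. If moreover $\det\D u\ge0$, they obtain $u\in C^1$. For weak extremals they show that the rank of $\D u$ is essentially constant.

\subsection{Full regularity for weak extremals}
\begin{theorem}\label{main}
Let $F$ satisfy \eqref{C} and \eqref{E}, and suppose that $m=2$ or that $F$ is frame indifferent. Let $u\in W^{1,2}_\loc(\Omega,\R^m)$ be a non-constant weak extremal. Then:
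\begin{enumerate}
\item $u\in C^{2,1}_\loc(\Omega)$ and $u$ is stationary;
\item the set $\Sigma\equiv\{\D u=0\}$ is discrete and $u\in C^\infty(\Omega\setminus\Sigma)$. For each $z_0\in\Sigma$ there are an integer $k\ge2$ and a matrix $B\ne0$ such that, near $z_0$ and for all $j\ge0$,
\begin{equation}\label{expansion}\big|\D^j\big(u(z)-u(z_0)-B(z-z_0)^k\big)\big|\le C_j|z-z_0|^{k+1-j};\end{equation}
\item $\|\D^2u\|_{L^\infty(B_r(z_0))}\le C(F)\,r^{-2}\|\D u\|_{L^2(B_{2r}(z_0))}$ whenever $B_{2r}(z_0)\Subset\Omega$.
\end{enumerate}
\end{theorem}

In \eqref{expansion} the matrix $B$ acts on $(z-z_0)^k\in\C\cong\R^2$. Neither the conclusion nor the alternative in the hypothesis is an artifact of the proof:

\begin{theorem}\label{sharp}
\begin{enumerate}
\item Let $F$ be frame indifferent, satisfy \eqref{C} and \eqref{E}, and not be a multiple of $|A|^2$. Then $F$ has a weak extremal which is not $C^3$. In the class \eqref{GTclass} it can be taken to be a minimizer.
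\item For $m\ge8$, some $F$ satisfying \eqref{C} and \eqref{E} has a Lipschitz weak extremal which is not $C^1$.
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
Part (ii) is derived from the example in \cite{GT2}. We do not settle the case $3\le m\le7$ without frame indifference, and we do not treat integrands depending on $u$.
\end{remark}

\begin{remark}[Method]
The argument of \cite{GT} starts from \eqref{inner}, which is not available here. Instead we show that $u$ and its conjugate map form a surface in $\R^{2m}$ with many quasiregular projections. For $m=2$ this surface is a pseudoholomorphic curve for one of Gromov's elliptic structures \cite{Gr,Mc,Si}, which motivated Section \ref{sec:alg}. For frame indifferent $F$, the projections come from the observation, credited to Hirsch in \cite[Lemma 5.1]{GT}, that the components of $u$ solve scalar elliptic equations.
\end{remark}

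\subsection{Application to Teichm\"uller problems}
Theorem \ref{main} gives a version of Lewy's theorem. For stationary points in the class \eqref{GTclass}, this was known outside a discrete set \cite[Theorem 1.7]{GT}.

\begin{corollary}\label{lewy}
Let $m=2$ and let $F$ be frame indifferent and satisfy \eqref{C} and \eqref{E}. Every injective weak extremal is a $C^\infty$ diffeomorphism onto its image.
\end{corollary}

A homeomorphism $f\in W^{1,1}_\loc$ has \emph{finite distortion} if $|\D f|^2\le2\K\det\D f$ for an a.e.\ finite function $\K\ge1$. We write $\K_f$ for the least one. Astala, Iwaniec, Martin and Onninen \cite{AIMO} conjectured that minimizers of convex means of $\K_f$ are diffeomorphisms, and the application in \cite{GT} concerns means of linear growth. For $L^p$ means, Iwaniec, Martin and Onninen \cite{IMO} conjectured that the Dirichlet problem in the disc has a diffeomorphic minimizer. We prove this.

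\begin{theorem}\label{Lp}
Let $1<p<\infty$, let $\Omega'$ be a bounded convex domain and $\Omega$ a Jordan domain. Let $f_0\colon\overline{\Omega'}\to\overline\Omega$ be a homeomorphism of finite distortion with $\K_{f_0}\in L^p(\Omega')$. Among homeomorphisms $f\colon\overline{\Omega'}\to\overline\Omega$ of finite distortion which agree with $f_0$ on $\p\Omega'$, the energy $\int_{\Omega'}\K_f^p$ attains its minimum at a $C^\infty$ diffeomorphism of $\Omega'$ onto $\Omega$.
\end{theorem}

Martin and Yao constructed minimizers in an enlarged class \cite{MY1} and studied their smoothness and uniqueness \cite{MY2}. They recently solved the analogous problem for analytically finite Riemann surfaces \cite{MY3}, where they note that in the disc one meets cracks issuing from the boundary. Like them, we approximate by better behaved problems and prove interior estimates. The new step is the exclusion of cracks in Section \ref{sec:cracks}.

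\subsection*{Outline and Notation}
Section \ref{sec:alg} contains the algebra and Section \ref{sec:blow} classifies blowups. Theorems \ref{main}, \ref{sharp} and \ref{Lp} are proved in Sections \ref{sec:main}, \ref{sec:sharp} and \ref{sec:Lp}. In Sections \ref{sec:alg}--\ref{sec:main}, $F$ is as in Theorem \ref{main}.

We write $R_\lambda$ for the matrix of multiplication by $\lambda\in\C$. Right multiplication by these matrices makes $\R^{m\times2}$ a complex vector space, and $\C_B\equiv\{BR_\lambda:\lambda\in\C\}$ is the complex line through $B\neq 0$. We use standard linear elliptic estimates and Gehring's lemma \cite{GM}, and the following facts on $K$-quasiregular maps \cite[Chapters 3 and 5]{AIM}.
\begin{itemize}
\item A non-constant one is a holomorphic function composed with a quasiconformal map (Stoilow). In particular its zeros are isolated and have positive index.
\item Locally bounded families are normal, and a limit of zero-free maps is zero-free or identically zero (Hurwitz).
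\item The oscillation on a disc is controlled by the $L^2$ norm of the gradient on a larger disc.
\end{itemize}

\section{Conformal invariance and quasiregular projections}\label{sec:alg}
By \eqref{C}, $F'$ is globally Lipschitz and $F'(AR_\lambda)=F'(A)R_\lambda$. Set
\[M(A)\equiv\begin{pmatrix}A\\F'(A)R_i\end{pmatrix}\in\R^{2m\times2},\qquad\text{so that}\quad M(AR_\lambda)=M(A)R_\lambda.\]
On a disc, \eqref{EL} holds if and only if there is $v$ such that $W=(u,v)$ satisfies $\D W=M(\D u)$. We call such a $W\in W^{1,2}_\loc$ a \emph{solution}, and we always write $u$ for its first $m$ components. Solutions are preserved by conformal changes of variable. The \emph{cones} $M(B)z^k$, with $B\ne0$ and $k\ge1$, are solutions.

\begin{lemma}\label{bilip}
For every unit vector $e\in\R^2$, the map $A\mapsto M(A)e$ is a bi-Lipschitz bijection $\R^{m\times2}\to\R^{2m}$, with constants independent of $e$. It is a diffeomorphism away from $0$.
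\end{lemma}
\begin{proof}
We may take $e=e_1$, so that $M(A)e=(Ae_1,F'(A)e_2)$. Write $A-B=a\otimes e_1+b\otimes e_2$. By \eqref{E}, $|(F'(B+b\otimes e_2)-F'(B))e_2|\ge\nu|b|$. Hence $\nu|b|\le|(F'(A)-F'(B))e_2|+C|a|$, which gives the lower Lipschitz bound. Surjectivity follows from invariance of domain.
\end{proof}

For $B\ne0$ let $P_B\equiv M(B)\R^2$. For each unit $e$ this plane equals $\{M(A)e:A\in\C_B\}$. Thus every non-zero vector of $\R^{2m}$ lies in exactly one of these planes, and
\begin{equation}\label{distP}c\dist(A,\C_B)\le\dist(M(A)e,P_B)\le C\dist(A,\C_B)\qquad\text{for all }|e|=1.\end{equation}

\emph{The case $m=2$.} Let $\pi_B$ be the orthogonal projection onto $P_B^\perp$. By \eqref{distP}, both singular values of $\pi_BM(A)$ are comparable to $\dist(A,\C_B)$. The set $\R^{2\times2}\setminus\C_B$ is connected, so we can identify $P_B^\perp$ isometrically with $\C$ in such a way that
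\begin{equation}\label{piB}\det\pi_BM(A)\ge c\dist(A,\C_B)^2\ge c'|\pi_BM(A)|^2\qquad\text{for all }A.\end{equation}

\emph{The frame indifferent case.} For a unit vector $\ell\in\R^m$ let $\pi_\ell(u,v)\equiv\ell\cdot u-i\,\ell\cdot v$. Put $\xi=A^T\ell$ and $A_0=A-\ell\otimes\xi$. The reflection in $\ell^\perp$ fixes $A_0$, so $F'(A_0)^T\ell=0$. Therefore $F'(A)^T\ell=\sigma_\ell(A)\xi$, where
\begin{equation}\label{sigma}\sigma_\ell(A)a\cdot b\equiv\int_0^1F''(A_0+t\,\ell\otimes\xi)[\ell\otimes a,\ell\otimes b]\,dt,\qquad\nu\le\sigma_\ell\le C.\end{equation}
It follows that
\begin{equation}\label{pil}\det\pi_\ell M(A)=\sigma_\ell(A)\xi\cdot\xi\ge\nu|A^T\ell|^2\ge c|\pi_\ell M(A)|^2.\end{equation}
If $m\ge3$, write $A=(A',A'')$ with $A'\in\R^{2\times2}$. The planar integrand $F_0(A')\equiv F(A',0)$ satisfies \eqref{C} and \eqref{E}, and $F'(A',0)=(F_0'(A'),0)$.

Let $\cP$ be the family of all the maps $\pi_B$ if $m=2$, and of all the maps $\pi_\ell$ if $m\ge3$. By \eqref{piB} and \eqref{pil}, \emph{$\pi W$ is $K$-quasiregular for every solution $W$ and every $\pi\in\cP$}, with $K=K(F)$. Finitely many elements of $\cP$ have trivial common kernel. Hence solutions are continuous, and a solution which is constant on an open set is constant.

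The next lemma lets us use null Lagrangians as in \v Sver\'ak's work on elliptic inclusions \cite{Sv}. Here the null Lagrangian depends on the base point.

\begin{lemma}\label{null}
For every $B$ there is a linear combination $N_B$ of the $2\times2$ minors on $\R^{2m\times2}$, with coefficients bounded independently of $B$, such that
\[N_B(M(A)-M(B))\ge c|A-B|^2\qquad\text{for all }A.\]
\end{lemma}
\begin{proof}
By homogeneity and continuity we may assume $|B|=1$. Let $m=2$, and let $\rho$ be the left inverse of $M(B)$ vanishing on $P_B^\perp$. Choose $\lambda$ with $|A-BR_\lambda|=d\equiv\dist(A,\C_B)$. Then $\rho(M(A)-M(B))=R_{\lambda-1}+O(d)$, and this matrix has determinant at least $\frac12|\lambda-1|^2-Cd^2$. By \eqref{piB}, $N_B(X)=\det\pi_BX+\e\det\rho X$ works for small $\e$.

If $m\ge3$, rotate the target so that $B=(B',0)$. Let $X'$ consist of the rows $1,2,m+1,m+2$ of $X$. Then $M(A)'$ differs by $O(|A''|)$ from the matrix which $F_0$ associates with $A'$. By \eqref{pil}, $N_B(X)=\sum_{j\ge3}\det\pi_{e_j}X+\e N_{B'}(X')$ works for small $\e$.
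\end{proof}

\section{Compactness and classification of blowups}\label{sec:blow}
Let $W$ be a solution, $\eta$ a cutoff function and $\tilde W=W-b-M(B)z$ with $b\in\R^{2m}$. Since $\int N_B(\D(\eta\tilde W))=0$, Lemma \ref{null} and Young's inequality give
\begin{equation}\label{cacc}\int\eta^2|\D u-B|^2\le C\int|\D\eta|^2|W-b-M(B)z|^2.\end{equation}

\begin{proposition}\label{compact}
A locally bounded sequence of solutions has a subsequence converging locally uniformly and strongly in $W^{1,2}_\loc$ to a solution.
\end{proposition}
\begin{proof}
By normality and \eqref{cacc}, we may assume that $W_n\to W$ locally uniformly and weakly in $W^{1,2}_\loc$, and that $|\D u_n-\D u|^2$ converges weakly to a measure $\mu$. Minors are weakly continuous, so Lemma \ref{null} gives, for every $B$,
\[c\,\mu\le N_B(\D W-M(B))\,dz\le C|(\D W-M(B))e_1|\,|\D W-M(B)|\,dz.\]
Thus $\mu$ has a density. Using a countable dense set of matrices, at a.e.\ $z$ the outer inequality holds for all $B$ simultaneously. By Lemma \ref{bilip} we can choose $B$ with $M(B)e_1=\D W(z)e_1$. Hence $\mu=0$.
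\end{proof}

\begin{proposition}\label{epsreg}
There is $\e_0>0$ with the following property. If $B\ne0$ and $\fint_{B_r}|\D u-B|^2\le\e_0^2|B|^2$, then in $B_{r/2}$ the map $u$ is smooth, $\D u\ne0$, and $|\D^{j+1}u|\le C_j|B|r^{-j}$.
\end{proposition}
\begin{proof}
We follow the usual scheme of partial regularity \cite{Ev,GM}, with $|B|=1$. By \eqref{cacc}, the Sobolev--Poincar\'e inequality and Gehring's lemma, there is $s\in(2,4)$ such that, for all balls and all matrices $\bar A$,
\[\Big(\fint_{B_{\rho/2}}|\D u-\bar A|^s\Big)^{2/s}\le C\fint_{B_\rho}|\D u-\bar A|^2.\]
Take for $\bar A$ the mean of $\D u$ on $B_\rho$, call the last average $E(\rho)$, and suppose $\frac12\le|\bar A|\le2$. Then $|F'(A)-F'(\bar A)-F''(\bar A)(A-\bar A)|\le C|A-\bar A|^{s/2}$ for all $A$. So the solution $w$ of $\ddiv(F''(\bar A)\D w)=0$ in $B_{\rho/2}$ with boundary values $u$ satisfies $\fint|\D u-\D w|^2\le CE(\rho)^{s/2}$. Consequently
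\[E(\delta\rho)\le C\delta^2E(\rho)+C\delta^{-2}E(\rho)^{s/2}\qquad(0<\delta<\tfrac14).\]
For small $\e_0$ this iterates at every centre in $B_{3r/4}$. It shows that $\D u$ is H\"older continuous there and stays close to $B$. Schauder estimates give the rest.
\end{proof}

In particular, the convergence in Proposition \ref{compact} is smooth near every point where the limit is $C^1$ with non-zero gradient.

\begin{lemma}\label{rigid}
Let $W\not\equiv0$ be an entire solution of polynomial growth with $W(0)=0$. Suppose that, for every $\pi\in\cP$, the map $\pi W$ vanishes either identically or only at $0$. Then $W$ is a cone.
\end{lemma}
\begin{proof}
It suffices to find $B$ with $\D u\in\C_B$ a.e. Indeed, in that case $W=M(B)h$ with $h$ holomorphic, and $h$ is a polynomial vanishing only at $0$.

If $m=2$, choose $B$ with $W(1)\in P_B$. Then $\pi_BW\equiv0$, and \eqref{distP} gives $\D u\in\C_B$.

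Let $m\ge3$. The linear map $\ell\mapsto\pi_\ell W(1)\in\C$ has a kernel of dimension at least $m-2$, and $\pi_\ell W\equiv0$ for $\ell$ in this kernel. After a rotation, $W$ is therefore an $\R^4$-valued solution for $F_0$. If $\pi_\ell W\equiv0$ for some unit $\ell\in\R^2$, we take $B=\ell^\perp\otimes e_1$.

Otherwise, define $\Pi\colon\R^4\setminus\{0\}\to\mathbb{CP}^1$ by $\Pi(M(A)e_1)=\C_A$. This is a $0$-homogeneous submersion, and $\ker\D\Pi(w)=P_B$ for $w\in P_B$. By \eqref{distP}, both singular values of $\D\Pi(w)M(A)$ are comparable to $\dist(A,\C_B)/|w|$. The pairs $(w,A)$ for which this is non-zero form a connected set. Hence, for one orientation of $\mathbb{CP}^1$, the map $\Pi\circ W$ is quasiregular on $\C\setminus\{0\}$. It omits the circle of lines $\C_{\ell^\perp\otimes e_1}$, because $P_{\ell^\perp\otimes e_1}\subset\ker\pi_\ell$. By Stoilow's factorization and Liouville's theorem it is constant. So $W$ takes values in one plane $P_B$, and $\D u\in\C_B$.
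\end{proof}

For a non-constant solution with $W(0)=0$, set
\[\omega(r)\equiv\max_{|z|\le r}|W|,\qquad W_r\equiv W(r\,\cdot)/\omega(r).\]

\begin{proposition}\label{blowup}
There is an integer $k\ge1$ such that every sequence $W_{r_n}$ with $r_n\to0$ has a subsequence converging to a cone of degree $k$. The convergence is smooth on $\C\setminus\{0\}$, and on $\C$ if $k=1$. Moreover $\omega(r)=r^{k+o(1)}$. If $W$ is entire with polynomial growth, the same statements hold as $r\to\infty$, with a degree $k_\infty$.
\end{proposition}
\begin{proof}
Each $\pi W\not\equiv0$ factors as $g\circ\chi$, with $\chi$ quasiconformal, $\chi(0)=0$, and $g$ holomorphic. In the entire case $g$ is a polynomial. Quasisymmetry of $\chi$, applied to finitely many $\pi$, gives $\omega(Rr)\le CR^N\omega(r)$ for $R\ge1$, provided $Rr$ is small (respectively, $r\ge1$). By Proposition \ref{compact}, a subsequence of $W_{r_n}$ converges to a non-zero entire solution of polynomial growth.

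For fixed $\pi$ with $\pi W\not\equiv0$, the maps $\pi W_{r_n}$ eventually have no zeros in any given compact subset of $\C\setminus\{0\}$. By Hurwitz's theorem and Lemma \ref{rigid}, the limit is a cone. Proposition \ref{epsreg} gives the smooth convergence.

Along a subsequence with a limit of degree $k$, the continuous function $r\p_r\log|\D u(re_1)|$ tends to $k-1$. Its set of limit points is connected, so $k$ does not depend on the subsequence. Finally $\omega(2r)/\omega(r)\to2^k$.
\end{proof}

\section{Theorem \ref{main}: Branch points and uniform estimates}\label{sec:main}
Fix $k\ge1$. On an annulus around $0$ where $u$ is smooth and $\D u\ne0$, define
\[Y\equiv M(\D u\,R_{z^{1-k}})e_1,\qquad d_k(r)\equiv\max_{|z|=r}\frac{r|\D Y|}{|Y|}.\]
For a cone of degree $k$, $Y$ is constant. In the local coordinate $x+iy=z^k/k$ we have $Y=\p_xW$ and $\p_yW=H(Y)$, where $H(M(A)e_1)\equiv M(A)e_2$. Thus $\p_yY=\cA\,\p_xY$ with $\cA=H'(Y)$. By Lemma \ref{bilip}, $\cA$ has no real eigenvalues. In polar coordinates $z=re^{i\theta}$, this is the elliptic system
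\begin{equation}\label{system}L_\cA Y\equiv\p_\theta Y-\cB\,r\p_rY=0,\qquad\cB\equiv(\cA\cos k\theta-\sin k\theta)(\cos k\theta+\cA\sin k\theta)^{-1}.\end{equation}

\subsection{The linearized system}
We first freeze $\cA$, and use a Cauchy formula in the manner of Douglis \cite{Do}.

\begin{lemma}\label{linear}
Let $\cA$ be a constant real matrix without real eigenvalues.
\begin{enumerate}
\item If $q\in C^1(\C\setminus\{0\})$, $L_\cA q=0$ and $|q|\le C(|z|^{3/4}+|z|^{-3/4})$, then $q$ is constant.
\item If $q\in C^0(\overline{B_1})\cap C^1(\overline{B_1}\setminus\{0\})$ and $|L_\cA q|\le C|z|^{3/2}$, then $|q(z)-q(0)|\le C'|z|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\zeta\notin\R$ let $t_\zeta(re^{i\theta})\equiv r(\cos k\theta+\zeta\sin k\theta)^{1/k}$, with the continuous branch equal to $r$ at $\theta=0$. Its argument is monotone in $\theta$, with non-zero derivative and total variation $2\pi$. So $t_\zeta$ is a bi-Lipschitz bijection of $\C$, locally uniformly in $\zeta$, and it is holomorphic in $\zeta$.

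Define $Z(z)\equiv t_\cA(z)$ by the holomorphic functional calculus. The values of $Z$ commute, $Z$ is Lipschitz, and $dZ=Z(dr/r+\cB\,d\theta)$. The Cauchy integral in $\zeta$ shows that $G(w,z)\equiv(Z(w)-Z(z))^{-1}$ exists and is $O(|w-z|^{-1})$. Hence
\begin{equation}\label{kernel}|G(w,z)-G(w,z')|\le\frac{C|z-z'|}{|w-z|\,|w-z'|}.\end{equation}
The form $G(\cdot,z)\,dZ$ is closed. Its period around $z$ is $2\pi\mathcal J$, where the invertible matrix $\mathcal J$ is the function $i\operatorname{sgn}\operatorname{Im}\zeta$ of $\cA$. Stokes' theorem on an annulus $\mathcal R\ni z$ centred at $0$ gives
\[2\pi\mathcal Jq(z)=\int_{\p\mathcal R}G\,dZ\,q+\int_{\mathcal R}G\,dZ\wedge dq,\qquad|dZ\wedge dq|\le C\frac{|L_\cA q|}{|w|}.\]
In both cases the inner boundary term vanishes as the inner radius tends to $0$. Subtract the formulas for $z$ and $z'$ and use \eqref{kernel}. In (i) we get $q(z)-q(z')=O(R^{-1/4})$ as the outer radius $R$ tends to infinity. In (ii) we take $R=1$ and $z'=0$, and note that $\int_{B_1}|w|^{-1/2}|w-z|^{-1}\,dw$ is bounded.
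\end{proof}

The next lemma is a three-annulus estimate of the kind introduced by Simon \cite{Sim}.

\begin{lemma}\label{neck}
There are $\e_k,C>0$ with the following property. Let $0\le r_1<r_2$, and suppose that $u$ is smooth, $\D u\ne0$ and $d_k\le\e_k$ on $\{r_1\le|z|\le r_2\}\setminus\{0\}$. Then
\[d_k(r)\le C\big[(r/r_2)^{3/4}+(r_1/r)^{3/4}\big]\qquad\text{for }r_1<r\le r_2.\]
\end{lemma}
\begin{proof}
Assume $d_k\not\equiv0$. Given $r$, let $r'$ maximize $\rho\mapsto d_k(\rho)e^{-\frac34|\log(\rho/r)|}$. The triangle inequality gives
\[d_k(\rho)\le d_k(r')e^{\frac34|\log(\rho/r')|}\quad\text{for all }\rho,\qquad d_k(r)\le\e_ke^{-\frac34|\log(r'/r)|}.\]
So it suffices to show that, for small $\e_k$, one of the ratios $r_2/r'$ and $r'/r_1$ is bounded by a constant depending only on $F$ and $k$.

Otherwise, after scaling, there are solutions with $r'=1$, $|Y_n(1)|=1$ and $\sup d_{k,n}\to0$, on annuli exhausting $\C\setminus\{0\}$. Along a subsequence, $Y_n$ converges locally uniformly to a constant $Y_0\neq0$. The maps $q_n\equiv(Y_n-Y_n(1))/d_{k,n}(1)$ satisfy
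\[|z||\D q_n|\le|Y_n|\max\{|z|,|z|^{-1}\}^{3/4}\]
and solve \eqref{system} with coefficients $H'(Y_n)$, which are locally uniformly Lipschitz. By Schauder estimates, a subsequence converges in $C^1_\loc$ to a solution of $L_{H'(Y_0)}q=0$ with $\max_{|z|=1}|\D q|=1$. This contradicts Lemma \ref{linear}(i).
\end{proof}

\subsection{Proof of (i) and (ii)}
Take $z_0=0$ and $W(0)=0$, and let $k$ be given by Proposition \ref{blowup}. If $k=1$, then $u$ is smooth near $0$ and $\D u(0)\ne0$.

Let $k\ge2$. In a punctured neighbourhood of $0$, the map $u$ is smooth, $\D u\ne0$, and $d_k(r)\to0$ as $r\to0$. Lemma \ref{neck} with $r_1=0$ gives $d_k(r)\le Cr^{3/4}$. Integrating, $Y$ has a limit $Y_0\ne0$ at the origin, and $|Y-Y_0|+|z||\D Y|\le C|z|^{3/4}$. Therefore
\[|L_{H'(Y_0)}Y|\le C|Y-Y_0|\,|z||\D Y|\le C|z|^{3/2}.\]
Lemma \ref{linear}(ii) yields $|Y-Y_0|\le C|z|$. Schauder estimates for \eqref{system} on dyadic annuli then give $|\D^j(Y-Y_0)|\le C_j|z|^{1-j}$. By Lemma \ref{bilip}, this is \eqref{expansion}, with $B$ defined by $M(kB)e_1=Y_0$.

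It follows that $\D u(0)=0$ and that $u\in C^{k,1}$ near $0$. Finally, \eqref{inner} holds classically outside $\Sigma$. Since $T(\D u)$ is continuous and $\Sigma$ is discrete, it holds in $\Omega$.\qed

\subsection{Proof of (iii)}
\begin{lemma}\label{liouville}
Let $W\not\equiv0$ be an entire solution with $W(0)=0$.
\begin{enumerate}
\item If $|W|\le C(1+|z|^2)$, then either $W$ is linear or $k_\infty=2$.
\item If $|W|\le C|z|^2$, then $W$ is a cone of degree $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $k_\infty\le2$. If $k_\infty=1$, Proposition \ref{blowup} gives $\sup_{B_R}|\D^2W|\le C\omega(R)/R^2\to0$. This proves (i).

In (ii), the degree $k$ at the origin is at least $2$. Fix a limit $M(B_0)z^k$ of $W_r$ as $r\to0$ and a limit $M(B_\infty)z^{k_\infty}$ as $r\to\infty$. For a dense set of $\pi\in\cP$, both $\pi M(B_0)$ and $\pi M(B_\infty)$ are non-zero, and so have positive determinant. For such $\pi$, the winding number of $\pi W$ is $k$ on some arbitrarily small circles and $k_\infty\le k$ on some arbitrarily large ones. Hence $\pi W$ vanishes only at $0$. By Hurwitz's theorem, Lemma \ref{rigid} applies.
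\end{proof}

The oscillation of $W$ is controlled by $\|\D u\|_{L^2}$, and $\D^2u$ is continuous. So it suffices to bound $|\D^2u(0)|$ for solutions near $\overline{B_1}$ with $W(0)=0$, $\omega(1)\le1$ and $\D u(0)\ne0$. Suppose that $|\D^2u_n(0)|\to\infty$ along a sequence of such solutions, and set $\Theta_n(r)\equiv\omega_n(r)/r^2$.

Call $r\le1$ \emph{flat} if $u_n$ satisfies the hypothesis of Proposition \ref{epsreg} on $B_{r/2}$. Small radii are flat. For flat $r$, that proposition and \eqref{cacc} give $|\D^2u_n(0)|\le C\Theta_n(r)$. Choose a flat $\rho_n$ such that no radius in $[2\rho_n,1]$ is flat. Let $s_n$ maximize $\Theta_n$ on $[\rho_n,1]$, and put $\Lambda_n\equiv\Theta_n(s_n)$. Then $\Lambda_n\to\infty$, and so $s_n\to0$.

A subsequence of $(W_n)_{s_n}$ converges to a non-zero entire solution of at most quadratic growth. This limit is not linear, since $2s_n$ is not flat. Hence it has $k_\infty=2$, and for some $L$ it satisfies $\D u\ne0$ and $d_2<\e_2/2$ on $\{|z|\ge L\}$.

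Let $t_n$ be the supremum of those $t\le1$ for which $\D u_n\ne0$ and $d_{2,n}\le\e_2$ on $\{Ls_n\le|z|\le t\}$. Then $t_n/s_n\to\infty$. By Lemma \ref{neck}, $\log|Y_n|$ has bounded oscillation on $\{Ls_n\le|z|<t_n\}$, so $|\D u_n|\ge c\Lambda_n|z|$ there. Now \eqref{cacc} gives $\omega_n(t_n)\ge c\Lambda_nt_n^2$, and in particular $t_n\to0$.

The solutions $W_n(t_n\,\cdot)/(\Lambda_nt_n^2)$ are bounded by $|z|^2$ for $s_n/t_n\le|z|\le1/t_n$. A subsequence therefore converges to a non-zero entire solution bounded by $|z|^2$. By Lemma \ref{liouville} the limit is a cone of degree $2$. Thus, for large $n$, we have $\D u_n\ne0$ and $d_{2,n}<\e_2$ on $\{t_n/2\le|z|\le2t_n\}$. This contradicts the definition of $t_n$.\qed

\section{Theorem \ref{sharp}: Counterexamples}\label{sec:sharp}
\begin{proof}[Proof of (i)]
Extremals of $F_0$ are extremals of $F$, so we may take $m=2$. Then $F$ depends only on the singular values. Let $\Phi(\lambda_1,\lambda_2)\equiv F(\diag(\lambda_1,\lambda_2))$ and $a\equiv\Phi_{22}/\Phi_{11}$, which is positive by \eqref{E}.

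Suppose that $a\equiv1$ on $\{\lambda_1>\lambda_2>0\}$. Then homogeneity forces $\Phi=c_1(\lambda_1+\lambda_2)^2+c_2(\lambda_1-\lambda_2)^2$ there, and $\Phi_2(1,0)=0$ forces $c_1=c_2$. This case is excluded. So there is a point $\lambda(0)$ of this sector at which $a=a_0\ne1$.

We use a hodograph construction. Starting from $\lambda(0)$, solve $\lambda_1'=a\lambda_2$, $\lambda_2'=\lambda_1$, and regard $a$ as a function of the parameter $s$. By Euler's identity, $\mu_j\equiv\Phi_j(\lambda(s))$ satisfy $\mu_2'=a\mu_1$ and $\mu_1'=\mu_2$. Let $\alpha''=a\alpha$, $\alpha(0)=1$, $\alpha'(0)=0$, and define
\[x\equiv\alpha(s)\cos\theta-1,\qquad y\equiv\alpha'(s)\sin\theta.\]
Then $x_s=y_\theta$ and $y_s=-ax_\theta$. These relations say that the forms
\[du\equiv e^{i\theta}(\lambda_1\,dx+i\lambda_2\,dy),\qquad dv\equiv ie^{i\theta}(\mu_2\,dx+i\mu_1\,dy)\]
are closed near $(s,\theta)=0$. Hence $(u,v)$ is a solution as a function of $w=x+iy$, wherever $w$ is a coordinate.

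Now $w=Q+O(|s|^3+|\theta|^3)$, where $Q=\frac12(a_0s^2-\theta^2)+ia_0s\theta$. The map $\sqrt Q$ is single-valued, $1$-homogeneous and bi-Lipschitz. So $z\equiv\sqrt w$ is a bi-Lipschitz coordinate near $0$, smooth away from $0$. We have $(s,\theta)=(s_1,\theta_1)(z)+O(|z|^2)$, where $s_1,\theta_1$ are $1$-homogeneous and $Q(s_1,\theta_1)=z^2$. As a function of $z$, the map $(u,v)$ is a Lipschitz solution. With $\Lambda=\lambda_1+\lambda_2$,
\[u_z=z\Lambda(s)e^{i\theta}=\Lambda(0)z+z\big(\Lambda'(0)s_1+i\Lambda(0)\theta_1\big)+O(|z|^3),\qquad\Lambda(0),\Lambda'(0)>0.\]
If $u$ were $C^3$, the middle term would be a polynomial in $z,\bar z$. Then $s_1$ and $\theta_1$ would be Laurent polynomials on $\{|z|=1\}$. But on this circle
\[(\sqrt{a_0}\,s_1+i\theta_1)^2=(1+a_0^{-1/2})z^2+(1-a_0^{-1/2})z^{-2},\]
and the right-hand side has simple zeros in $\C\setminus\{0\}$. Hence $u\notin C^3$.

In the class \eqref{GTclass}, convexity of $f$ gives
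\[F(A+X)-F(A)-\langle F'(A),X\rangle\ge f_1|X|^2+f_2\det X,\]
where $f_1,f_2$ are evaluated at $(|A|^2,\det A)$. For $A=\D u(z)$, the coefficient $f_2$ depends only on $s$, so its oscillation on a small disc is small. As $\det$ is a null Lagrangian, $u$ is a minimizer on such a disc.
\end{proof}

\begin{proof}[Proof of (ii)]
It suffices to treat $m=8$, since we can add the Dirichlet energy of further components. By \cite{GT2}, a smooth, strongly polyconvex $G\colon\R^{6\times2}\to\R$ has a Lipschitz minimizer $w$ in the unit disc which is smooth away from $0$ and is not $C^1$. In particular $w$ is stationary. For $(X,A)\in\R^{2\times2}\times\R^{6\times2}$ set
\[P\equiv G(AX^{-1})\det X+|X-\cof X|^2,\qquad Q\equiv|X|^2+|A|^2-L\det X,\]
with $L$ so large that $Q(\mathrm{Id},\D w)\le-1$. We consider $P$ on $\mathcal C\equiv\{|X|^2+|A|^2\le2L\det X\}\setminus\{0\}$. Adding a constant to $G$, we may assume $P>0$ there.

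Both $P$ and $Q$ satisfy \eqref{C} and \eqref{E}. For $P$, the second derivative in the direction $(\xi,b)\otimes n$ is
\[\det X\,G''(AX^{-1})[N,N]+4|\xi|^2|n|^2,\qquad N=(b-AX^{-1}\xi)\otimes X^{-T}n.\]
Let $\psi$ be smooth and convex, with $\psi(t)=1$ for $t\le0$ and $\psi(t)=t$ for $t\ge2$. Choose $\Lambda$ with $\Lambda Q>2P$ on $\p\mathcal C\setminus\{0\}$. Put $F\equiv P\,\psi(\Lambda Q/P)$ on $\mathcal C$ and $F\equiv\Lambda Q$ elsewhere. The function $(a,b)\mapsto a\psi(b/a)$ is convex for $a>0$, and its partial derivatives are non-negative and never both zero. So $F$ satisfies \eqref{C} and \eqref{E}.

Near $(\mathrm{Id},\D w)$ we have $F=P$. Hence $F'(\mathrm{Id},\D w)$ consists of the stress-energy tensor of $w$ and of $G'(\D w)$. Both are divergence free, so $z\mapsto(z,w(z))$ is a weak extremal.
\end{proof}

\section{Theorem \ref{Lp}: Minimizers of mean distortion}\label{sec:Lp}
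\begin{proof}[Proof of Corollary \ref{lewy}]
By Theorem \ref{main} it suffices to show that $\det\D u\ne0$. Suppose that $\det\D u(z_0)=0$. We claim that some level set of some $\ell\cdot u$ contains at least four arcs issuing from $z_0$. This contradicts injectivity, since $u$ maps these arcs into a line.

If $\D u(z_0)=0$, the claim follows from \eqref{expansion}, with any $\ell$ such that $B^T\ell\ne0$. Otherwise choose $\ell$ with $\D u(z_0)^T\ell=0$. By \eqref{sigma}, near $z_0$ the non-constant function $\ell\cdot u$ solves a linear elliptic equation with smooth coefficients $\sigma_\ell(\D u)$, and $z_0$ is a critical point. By the Hartman--Wintner theorem \cite{HW}, in suitable linear coordinates it is asymptotic, together with its gradient, to a constant plus a homogeneous harmonic polynomial of degree at least $2$. The claim follows.
\end{proof}

\subsection{Approximation by injective extremals}
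By Carath\'eodory's theorem we may assume that $\Omega=\DD$. Let $E$ be the infimum in Theorem \ref{Lp}. If $f$ is a competitor of finite energy, then $u=f^{-1}$ lies in $W^{1,2}(\DD)$ and has finite distortion, and $\K_u\circ f=\K_f$ a.e.\ \cite{HK}.

Fix a smooth $\chi\colon\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $n\geq2$ define $\Psi_n$ by
\[\Psi_n(t)=t^p\ \text{ on }[0,n],\qquad t\Psi_n''(t)=(p-1)\chi(t-n)\Psi_n'(t).\]
Then $\Psi_n$ is convex and $\Psi_n(t)\le t^p$. Since $\Psi_n'(t)/t^{p-1}$ is non-increasing, we also have $t\Psi_n'\le p\Psi_n$. For large $t$, $\Psi_n(t)=a_nt-b_n$. So $G_n(t)\equiv\Psi_n(t)-a_nt+b_n$ is convex, non-increasing and eventually zero. The integrand
\[F_n(A)\equiv\frac{a_n}2|A|^2+|\det A|\,G_n\Big(\frac{|A|^2}{2|\det A|}\Big)\]
is coercive and polyconvex, and satisfies \eqref{C} and \eqref{E}. It equals $(\Psi_n(\K_A)+b_n)\det A$ when $\det A>0$, where $\K_A=|A|^2/(2\det A)$.

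Let $u_n$ minimize $\int_\DD F_n(\D u)$ in $f_0^{-1}+W^{1,2}_0$. Writing $F_n$ in the form \eqref{GTclass}, we have $\ddiv(\D u_n\,\sigma)=0$, where
\[\sigma=2f_1\mathrm{Id}+\frac{f_2}{\det\D u_n}\cof(\D u_n^T\D u_n)\]
is bounded and uniformly elliptic for each $n$ \cite[Lemma 5.1]{GT}. In particular $u_n\in C^0(\overline\DD)$. By a theorem of Alessandrini and Nesi \cite{AN}, a solution of such a system whose boundary values are a homeomorphism onto a convex curve is a homeomorphism. Corollary \ref{lewy} then shows that $u_n\colon\DD\to\Omega'$ is a smooth diffeomorphism. Changing variables and using minimality, the inverse $f_n$ satisfies
\begin{equation}\label{energy}\tfrac12\int_\DD|\D u_n|^2\le\int_{\Omega'}\Psi_n(\K_{f_n})\le E.\end{equation}

We drop the index $n$ for a moment. Write $\K_u=\cosh\tau$ and $h(\tau)\equiv\Psi_n(\cosh\tau)$, and set
\begin{equation}\label{kappa}\kappa\equiv h''/h',\qquad\text{so that}\quad\coth\tau\le\kappa\le\coth\tau+p-1,\quad\sinh\tau\le h'\le ph.\end{equation}
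Equation \eqref{inner} says that $\phi\equiv2\Psi_n'(\K_u)u_z\overline{u_{\bar z}}$ is holomorphic, and we have $|\phi|=h'(\tau)\det\D u$. We may assume $\phi\not\equiv0$, as otherwise $f_n$ is conformal and is the desired minimizer.

Away from the zeros of $\phi$, use the natural coordinate $x+iy=\int\sqrt\phi\,dz$. In it,
\[u_x=\lambda_1e^{i\theta},\qquad u_y=i\lambda_2e^{i\theta},\qquad\lambda_1^2=e^\tau/h'(\tau),\qquad\lambda_2^2=e^{-\tau}/h'(\tau).\]
The identity $u_{xy}=u_{yx}$ reads $\lambda_1\theta_y=\p_x\lambda_2$ and $\lambda_2\theta_x=-\p_y\lambda_1$. Equivalently,
\begin{equation}\label{dtheta}d\theta=V(\tau)_y\,dx+s(\tau)_x\,dy,\qquad V(\tau)\equiv\int_1^\tau e^t\frac{\kappa-1}2\,dt,\quad s(\tau)\equiv\int_\tau^\infty e^{-t}\frac{\kappa+1}2\,dt.\end{equation}

\begin{lemma}\label{distortion}
The functions $\K_{f_n}$ are locally bounded in $\Omega'$, uniformly in $n$.
\end{lemma}
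\begin{proof}
Regard $\tau$ as a function on $\Omega'$, and let $\p_1,\p_2$ denote derivatives along the orthonormal frame $e^{i\theta},ie^{i\theta}$. The form \eqref{dtheta} is closed. After changing variables, this says that
\[\int_{\Omega'}(\kappa+1)\,\p_1\tau\,\p_1\varphi+(\kappa-1)\,\p_2\tau\,\p_2\varphi=0\]
for Lipschitz $\varphi$ with compact support in $\{\tau>0\}$. In particular $\tau$ satisfies the maximum principle. Take $\varphi=\eta^2(h'(\tau)-h'(\delta))_+$, with $\eta$ a cutoff, and let $\delta\to0$. We obtain
\[\int\eta^2h''(\kappa-1)|\D\tau|^2\le4\int(\kappa+1)\frac{h'^2}{h''}|\D\eta|^2\le8\int h'|\D\eta|^2.\]
By \eqref{kappa}, $h''(\kappa-1)\ge\frac12h'(\kappa^2-1)\ge1/(2h')$. The Cauchy--Schwarz inequality and \eqref{energy} now give
\[\int\eta|\D\tau|\le4\|\D\eta\|_\infty\int_{\Omega'}h'\le4pE\|\D\eta\|_\infty.\]
As $\tau\le h'$, the function $\tau$ is bounded in $W^{1,1}_\loc$. So, in any annulus compactly contained in $\Omega'$, it is uniformly bounded on some concentric circle. The maximum principle bounds it inside this circle.
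\end{proof}

\subsection{The limit map}
By \eqref{energy}, the Courant--Lebesgue lemma and the maximum principle, the maps $u_n$ are equicontinuous on $\overline\DD$. Pass to a subsequence such that
\begin{itemize}
\item $u_n\to u$ uniformly on $\overline\DD$ and weakly in $W^{1,2}$;
\item $f_n\to f$ locally uniformly in $\Omega'$, which is possible by Lemma \ref{distortion};
\item $\phi_n\to\phi$ locally uniformly in $\DD$, which is possible since $\int|\phi_n|\le pE$.
\end{itemize}
Then $u\circ f=\mathrm{id}$, and $f$ is a homeomorphism of $\Omega'$ onto $U\equiv u^{-1}(\Omega')\subset\DD$. The relatively closed set $S\equiv\DD\setminus U$ is mapped by $u$ into $\p\Omega'$, so $|u_n(S)|\to0$.

On an open set compactly contained in $U$ we have $\K_{u_n}<N$ for some $N$ and all large $n$. There $u_n$ is a weak extremal of the fixed integrand $F_N$, because $F_n-F_N$ is a multiple of $\det$ on the relevant matrices. By Theorem \ref{main}(iii) and Corollary \ref{lewy}, $u_n\to u$ in $C^1_\loc(U)$ and $u\colon U\to\Omega'$ is a smooth diffeomorphism. Fatou's lemma gives $\int\K_f^p\le E$. \emph{It remains to prove that $S=\emptyset$.}

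For $n\ge N$ and $t\ge N$ we have $\Psi_n(t)\ge N^{p-1}t$. Hence $\int_S|\D u_n|^2\le2N|u_n(S)|+2N^{1-p}E$, and so $\D u=0$ a.e.\ in $S$. Comparing $u_n$ with $u$ now gives $\int\Psi_n(\K_{f_n})\le\int\K_f^p$. Together with pointwise convergence, this shows that $\Psi_n(\K_{f_n})\to\K_f^p$ in $L^1(\Omega')$. Therefore
\[\int_S|\phi_n|\le p\int_{u_n(S)}\Psi_n(\K_{f_n})\to0.\]
If $\phi\equiv0$, then $u$ is holomorphic in $\DD$, hence open, and $S=\emptyset$. From now on we assume $\phi\not\equiv0$, so that $|S|=0$.

\subsection{Exclusion of cracks}\label{sec:cracks}
We use the flat metrics $|\phi_n||dz|^2$, with area elements $dA_n$. The derivatives $\eta_{xx}$, $\eta_{yy}$ and the Hessian $\nabla^2\eta$ are taken in natural coordinates of $\phi_n$. They do not depend on the choice of such coordinates.

\begin{lemma}\label{test}
Let $\eta_n$ be supported in a fixed compact subset of $\DD$, Lipschitz for the flat metric, and locally $C^{1,1}$ away from the zeros of $\phi_n$. Suppose that:
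\begin{enumerate}
\item $\|\eta_n\|_\infty+\|\nabla^2\eta_n\|_{L^{3/2}(dA_n)}\le C$;
\item $(\eta_n)_{yy}\ge0$ outside a fixed compact subset of $U$;
\item $(\eta_n)_{yy}\ge c>0$ on a fixed disc $\omega$ whose closure contains no zero of $\phi$.
\end{enumerate}
Then $\omega\subset U$.
\end{lemma}
\begin{proof}
For $u_n$ we have $d\theta=d\arg(u_n)_z-\frac12d\arg\phi_n$, and the first form is exact. Let $z_j$ be the zeros of $\phi_n$, with multiplicity. Near them, $V_n$ and $s_n$ have at most logarithmic singularities. So we may integrate by parts in \eqref{dtheta}, and we find
\[\Big|\int\big(V_n(\eta_n)_{yy}-s_n(\eta_n)_{xx}\big)dA_n\Big|=\Big|\int d\eta_n\wedge d\theta\Big|\le\pi\sum_j|\eta_n(z_j)|\le C.\]
By \eqref{kappa},
\[s_n+V_n^-\le C(1+\log^+\tau_n^{-1})\le C(1+\log^+\lambda_1).\]
The total area and $\int\lambda_1^2\,dA_n\le\int|\D u_n|^2$ are bounded. Hence $s_n$ and $V_n^-$ are bounded in $L^3(dA_n)$. Moreover, $V_n^+$ is uniformly bounded on compact subsets of $U$. It follows from (i)--(iii) that $\int_\omega V_n^+\,dA_n\le C$.

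For $\cosh\tau\le n$ we have $\kappa-1\ge(p-1)\tanh\tau$. Since $p>1$, this gives $V_n^+(\tau)\ge c\cosh\tau-C$ in that range. By Fatou's lemma, $\K_u\in L^1(\omega)$. The Iwaniec--\v Sver\'ak theorem \cite{IS} states that a non-constant planar $W^{1,2}$ map with integrable distortion is open. Thus $u(\omega)$ is an open subset of $\overline{\Omega'}$, and so $\omega\subset U$.
\end{proof}

A \emph{vertical trajectory} of $\phi$ is a maximal curve $\{x=\text{const}\}$ containing no zeros of $\phi$.

\medskip\noindent\textbf{Step 1:} \emph{a vertical trajectory which meets $U$ is contained in $U$.}

Consider a compact vertical segment, written as $\{0\}\times[0,l]$ in natural coordinates, with $(0,l)\in U$. Choose $\delta$ so small that $[-\delta,\delta]\times[l-\delta,l+\delta]\subset U$. Let $\beta,\gamma\ge0$ be smooth functions supported in $[-\delta/2,\delta/2]$ and $[0,l+\delta/2]$ respectively, with $\beta(0)>0$ and $\gamma''>0$ on $(0,l-\delta/2]$.

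Near the segment, the natural coordinates of $\phi_n$ converge to those of $\phi$. In these coordinates put $\eta_n\equiv\beta(x)\gamma(y)$. Lemma \ref{test} shows that $\{0\}\times(0,l-\delta/2)\subset U$, and the claim follows.

\medskip\noindent\textbf{Step 2:} \emph{if $z_0\in S$ is a zero of $\phi$, at least two of the vertical trajectories issuing from $z_0$ lie in $S$.}

Suppose that all of them, except possibly one called $\Gamma$, lie in $U$. Any other trajectory passing close to $z_0$ runs alongside two of those issuing from $z_0$. So it meets $U$, and by Step 1 it lies in $U$. Thus $S\subset\Gamma\cup\{z_0\}$ near $z_0$.

Let $\Delta_t$ be the $\phi$-disc of radius $t$ about $z_0$, and fix a small $r$. Let $a\in\Gamma$ be at distance $2r$ from $z_0$, and let $\rho_n$ be the $\phi_n$-distance from $a$. Near $z_0$, shortest paths for $\phi_n$ are unique and consist of straight segments joined at zeros \cite[Chapter V]{St}. Hence $\rho_n$ is $C^1$ away from $a$ and the zeros. It is piecewise a constant plus the Euclidean distance to the last vertex of the shortest path. In particular,
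\[0\le\nabla^2\rho_n\le\sum_b\dist_n(\cdot,b)^{-1},\]
where $b$ ranges over $a$ and the boundedly many zeros of $\phi_n$ near $z_0$. As the cone angles have bounded sum, discs of radius $t$ have area at most $Ct^2$. So the right-hand side is bounded in $L^{3/2}(dA_n)$.

Let $\xi$ be a smooth cutoff supported in $\Delta_{2r}$ and equal to $1$ on $\Delta_{3r/2}$. Let $\gamma$ be smooth, with $\gamma=0$ on $[0,r]$ and $\gamma''>0$ on $(r,\infty)$. Put $\eta_n\equiv\xi\,\gamma(\rho_n)$. For large $n$, the set $\{\D\xi\ne0,\ \rho_n\ge r\}$ stays away from $\Gamma$, so it lies in a fixed compact subset of $U$. Elsewhere,
\[(\eta_n)_{yy}\ge\xi\,\gamma''(\rho_n)(\p_y\rho_n)^2\ge0.\]
This is bounded below near the point of $\Gamma$ at distance $r/2$ from $z_0$. By Lemma \ref{test} and Step 1, $\Gamma\subset U$. Then $z_0$ is an isolated point of $S$, which is impossible because $U$ is simply connected.

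\medskip\noindent\textbf{Conclusion.}
Suppose that $S\ne\emptyset$. By Steps 1 and 2, $S$ contains a vertical trajectory, and this can be continued inside $S$ through every zero that it reaches. So $S$ contains a maximal geodesic of $\phi$. In a simply connected domain, every maximal geodesic of a holomorphic quadratic differential is a cross-cut \cite[Theorem 15.1]{St}, and therefore separates the domain. This is impossible, since $U=\DD\setminus S$ is connected and dense.

Hence $S=\emptyset$, and $u\colon\overline\DD\to\overline{\Omega'}$ is a continuous bijection which is a smooth diffeomorphism in $\DD$. Its inverse $f$ has the prescribed boundary values and satisfies $\int\K_f^p\le E$. This proves Theorem \ref{Lp}.\qed

\end{document}
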